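\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lag}{\operatorname{lag}}
\newcommand{\rmin}{r_{\min}}
\newcommand{\rmax}{r_{\max}}

\title[Finitary isomorphisms of hyperbolic flows]{Finitary isomorphisms of hyperbolic flows and finite-entropy renewal point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that entropy is a complete invariant for finitary isomorphism among weakly mixing suspension flows over shifts of finite type, with H\"older roof functions and H\"older equilibrium states. This is a continuous-time counterpart of the Keane--Smorodinsky theorem. It applies to mixing Anosov flows, to geodesic flows in negative curvature, and to non-arithmetic renewal point processes with finitely many jump lengths. No rate of mixing and no Diophantine condition is assumed.
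\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Ornstein~\cite{Orn73} proved that Bernoulli flows are classified by their entropy. The theorem owes much of its interest to its finite-entropy examples, which include the Totoki flow~\cite{Orn70}, geodesic flows in negative curvature~\cite{OW} and mixing Anosov flows~\cite{Ratner}. The isomorphisms it produces are only known to be measurable, so an observation of one system with finite precision need not determine anything about the other.

Call a factor map \textbf{finitary} if its restriction to some invariant set of full measure is continuous. A \textbf{finitary isomorphism} is an isomorphism which restricts to a homeomorphism between invariant sets of full measure. For finite-valued processes in discrete time, this says that the coding windows in both directions are almost surely finite. The basic result in that setting is the following.

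\begin{thm}[Keane--Smorodinsky~\cite{KS1,KS2}]\label{thm:KS}
Stationary mixing finite-state Markov chains of equal entropy are finitarily isomorphic.
\end{thm}

A finitary theory for flows has been developed by Soo and Wilkens~\cite{SW}, Soo~\cite{Soo}, Kosloff and Soo~\cite{KoS} and Spinka~\cite{Spinka}. Their maps are \textbf{strongly finitary}: the output on a bounded interval is determined exactly by the input on an almost surely bounded interval. For example:

\begin{thm}[Spinka~\cite{Spinka}]\label{thm:Spinka}
There is a strongly finitary isomorphism between a stationary renewal point process and a Poisson point process exactly when the jump distribution has exponential tails and one of its convolution powers is non-singular.
\end{thm}

All of these results concern flows of infinite entropy. Their proofs use a continuously distributed waiting time, which can be resampled and can store an unlimited amount of information. In finite entropy there is no such variable, and the strong notion runs into an arithmetic obstruction. For instance, a renewal process with jumps $\sqrt3$ and $\sqrt5$ is never a strongly finitary factor of one with jumps $1$ and $\sqrt2$ (Proposition~\ref{prop:strong}). We show that for finitary maps there is no obstruction besides entropy.

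A \textbf{Gibbs flow} is a suspension flow over a topologically mixing shift of finite type with more than one point, under a positive H\"older roof function, with the invariant probability measure induced by the equilibrium state of a H\"older potential. It is \textbf{non-arithmetic} if the periods of its closed orbits are not contained in a discrete subgroup of $\R$. This is equivalent to weak mixing~\cite[Chapters 5 and 6]{PP}.

\begin{thm}\label{thm:main}
Two non-arithmetic Gibbs flows are finitarily isomorphic if and only if they have the same entropy.
\end{thm}

Symbolic dynamics transfers this to smooth systems. By a \textbf{hyperbolic flow} we mean the restriction of a $C^1$ flow to a basic hyperbolic set which is neither a point nor a single closed orbit, together with the equilibrium state of a H\"older potential. A hyperbolic flow is weakly mixing whenever it is topologically mixing~\cite{BR,Ratner}.

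\begin{thm}\label{thm:hyperbolic}
Two weakly mixing hyperbolic flows are finitarily isomorphic if and only if they have the same entropy. The same holds for a weakly mixing hyperbolic flow and a non-arithmetic Gibbs flow.
\end{thm}

In particular, entropy classifies all mixing Anosov flows with their SRB measures or measures of maximal entropy, regardless of dimension.

The proof of Theorem~\ref{thm:KS} rests on markers which occur at the same times in two processes. Two flows need not have any time difference in common, so we proceed differently. We impose a sequence of rules, each saying that certain long words in one flow force long words in the other, at times which are prescribed only up to a tolerance. The tolerances tend to zero, and the directions of the rules alternate. The task is to show that every finite set of these rules is obeyed by some coupling. The induction carries two properties. The first is that a coupling can be continued even after small changes in its marginals. The second is that, while one flow follows a fixed word, the other can adjust its timing to a prescribed phase. The second property is where non-arithmeticity enters.

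Section~\ref{sec:app} gives applications, and Section~\ref{sec:prelim} contains definitions and background. Rules and couplings are set up in Section~\ref{sec:plans}. The adjustment of timing is treated in Section~\ref{sec:steering}, and the inductive step in Section~\ref{sec:step}. Theorems~\ref{thm:main} and~\ref{thm:hyperbolic} are proved in Section~\ref{sec:proof}.

\section{Applications}\label{sec:app}

Consider a stationary renewal point process whose jump distribution $T$ has finite support with at least two points. With the vague topology, it is a Gibbs flow over the i.i.d.\ sequence of its jumps. By Abramov's formula its entropy is $H(T)/\E T$, where $H$ is Shannon entropy. We obtain a finite-entropy companion to Theorem~\ref{thm:Spinka}.

\begin{cor}\label{cor:renewal}
Let $T$ and $T'$ be finitely supported jump distributions, neither of which is supported in a discrete subgroup of $\R$. The corresponding stationary renewal point processes are finitarily isomorphic if and only if $H(T)/\E T=H(T')/\E T'$.
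\end{cor}

Theorem~\ref{thm:main} applies in the same way to non-arithmetic irreducible Markov-colored point processes with finitely many colors and jump lengths. (If the underlying chain is periodic, use the return map to a cyclic class as the base.) The corollary fails for strongly finitary maps.

\begin{prop}\label{prop:strong}
Let $X$ and $Y$ be stationary renewal point processes with finitely supported jump distributions. If $Y$ is a strongly finitary factor of $X$, then the groups generated by the two supports have a non-zero element in common.
\end{prop}

\begin{proof}
Almost surely, the restriction of $X$ to some bounded interval $I$ determines a point $y$ of $Y$. We may assume that $I$ contains a point of $X$. Since every possible finite sequence of jumps recurs, there is $t\ne0$ such that the restriction of $X$ to $I+t$ is an exact translate of its restriction to $I$. By equivariance, $y+t$ is a point of $Y$. Thus $t$ lies in both groups.
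\end{proof}

The geodesic flow of a smooth closed negatively curved manifold is a mixing Anosov flow, and its Liouville measure is the equilibrium state of a H\"older potential~\cite{BR}.

\begin{cor}\label{cor:geodesic}
Let two closed negatively curved manifolds, of any dimensions, have the same Liouville entropy. Then their geodesic flows are conjugate by a measure-preserving homeomorphism between invariant sets of full Liouville measure. Each is also finitarily isomorphic to a renewal point process with two jump lengths.
\end{cor}

The entropies can always be made equal by rescaling one metric. The null sets cannot be dispensed with: two negatively curved surfaces whose geodesic flows are conjugate by a homeomorphism of the whole phase spaces are isometric~\cite{Croke,Otal}.

We also obtain a finitary form of Sinai's factor theorem.

\begin{cor}
Let each of $X$ and $Y$ be a non-arithmetic Gibbs flow or a weakly mixing hyperbolic flow. Then $Y$ is a finitary factor of $X$ if and only if $h(Y)\le h(X)$.
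\end{cor}

\begin{proof}
Necessity is clear. Suppose that $h(Y)\le h(X)$. Take a renewal point process of entropy $h(Y)$ with two incommensurable jump lengths. Give its points i.i.d.\ colors, chosen so that the colored process has entropy $h(X)$. The uncolored and colored processes are finitarily isomorphic to $Y$ and $X$, and forgetting the colors is continuous.
\end{proof}

\section{Preliminary definitions and background}\label{sec:prelim}

\subsection{Gibbs flows}

We use standard facts from~\cite{BowenBook,PP}. The base of a Gibbs flow is the set of bi-infinite paths in a finite directed graph, whose vertices we call \textbf{letters}. A \textbf{word}, a \textbf{past} and a \textbf{future} are a finite, a left-infinite and a right-infinite path. Concatenations are always understood to be paths. We write $a\prec x$ if $a$ is a prefix of $x$, and $[a]$ for the set of futures beginning with $a$.

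By Sinai's lemma, followed by averaging along orbits, the roof is cohomologous to a positive H\"older function $r$ of the past. This change gives a topologically conjugate flow, so we assume that the roof is $r$. A point of the flow is then a \textbf{trajectory}: a bi-infinite path whose letters occupy consecutive time intervals, the interval of a letter having length $r(p)$, where $p$ is the past ending with that letter. The space of trajectories is compact.

Let $r_p(a)$ be the \textbf{duration} of the word $a$ when it follows the past $p$, and let $\mu_p$ be the conditional law of the future given $p$. Both $r_p(a)$ and $-\log\mu_p[a]$ are ergodic sums of H\"older functions of the past. Hence there are $C>0$ and $\theta<1$ such that
\begin{equation}\label{eq:distortion}
|r_p(a)-r_{p'}(a)|\le C\theta^k,\qquad \big|\log\mu_p[a]-\log\mu_{p'}[a]\big|\le C\theta^k
\end{equation}
whenever $a$ may follow both $p$ and $p'$, and these agree in their last $k\ge0$ letters. The \textbf{nominal duration} of $a$ is $\min_p r_p(a)$. Let $x^T$ be the longest prefix of $x$ with duration at most $T$ after $p$. The ergodic theorem and Abramov's formula give
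\begin{equation}\label{eq:SMB}
-\tfrac1T\log\mu_p[x^T]\longrightarrow h\qquad\text{for $\mu_p$-almost every }x,
\end{equation}
where $h$ is the entropy of the flow.

From now on, $X$ and $Y$ are non-arithmetic Gibbs flows of the same entropy $h$. We write $\mu_p$ and $\nu_q$ for their conditional laws, and $\rmin$ and $\rmax$ for common bounds on their roofs.

\subsection{Special words}

We make the following choices in each of the two flows, using the same notation in both.

Let $o$ be a word which goes once around a shortest cycle of the graph, and let $\ell$ (or $\ell_X$, $\ell_Y$) be the period of this closed orbit. A shortest cycle has no chords, and the graph is not a cycle, so some letter lies off $o$. Let $\star$ be a letter whose distance to the cycle is maximal. To \textbf{pad} a word or a past is to continue it along a fixed shortest path to the cycle, and then along the cycle, stopping at the end of a copy of $o$. Padding never produces the letter $\star$. We write $\overline w$ for the shortest padded version of $w$.

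An \textbf{excursion} is a possibly empty word $b$ for which $o^{-\infty}b\,o^\infty$ is a path. Its \textbf{gain} is
\[ g(b):=\lim_{k\to\infty}\big(r_{o^{-\infty}}(b\,o^k)-k\ell\big). \]
Let $z$ be a word going around a closed orbit other than that of $o$. If possible, choose it so that its period $\ell(z)$ is an irrational multiple of $\ell$. Fix words $f,f'$ such that $e_j:=fz^jf'$ is an excursion for all $j\ge1$. Let $e$ be one of the $e_j$ which is not a subword of $o^\infty$.

The paths $o^{-\infty}e_jo^\infty$ have, in total, only polynomially many subwords of each length, while the base has exponentially many. We may therefore fix a word, the \textbf{marker}, which ends with $\star$ and occurs in none of these paths. Padding never completes an occurrence of the marker.

\subsection{Background}

Our notion of finitary map is that of Denker and Keane~\cite{DK}. Meyerovitch and Spinka~\cite{MS} compare it with the notion based on coding windows. In discrete time, Rudolph~\cite{Rud82} extended Theorem~\ref{thm:KS} to countable-state chains with exponential return times. On the other hand, Gabor~\cite{Gabor} showed that several central theorems of Ornstein theory have no finitary version. We know of no published finitary isomorphism theorem for mixing flows of finite entropy.

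Our proof borrows several ideas. Building nested couplings, in which each process alternately determines more of the other, is the method of Keane and Smorodinsky; see also~\cite{BKS}. We replace their marriage lemma by a random choice, in the spirit of Wyner's covering argument~\cite{Wyner}. Adjusting time by means of incommensurable lengths is familiar from the work of Rudolph~\cite{Rud76} and of Quas and Soo~\cite{QS}, and making repeated attempts at an approximate meeting is familiar from coupling proofs of Blackwell's theorem~\cite{Lindvall}. The proof uses finiteness of the alphabet throughout, and gives no useful bound on the windows.

\begin{quest}
Does Corollary~\ref{cor:renewal} extend to all non-arithmetic jump distributions with exponential tails? Does Theorem~\ref{thm:hyperbolic} extend to dispersing billiard flows?
\end{quest}

\section{Rules and plans}\label{sec:plans}

\subsection{Rules}

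A \textbf{rule} from $X$ to $Y$ consists of the following data.
\begin{itemize}
\item A set $B$ of $X$-pasts which is determined by finitely many letters and contains no past of the closed orbit of $o$. A position in an $X$-trajectory whose past lies in $B$ is a \textbf{trigger}.
\item An integer $J$ and a finite set of $X$-words, the \textbf{dictionary}. Every dictionary word has more than $J$ letters and ends with the marker.
\item A \textbf{tolerance} $\tau>0$.
\item For every dictionary word $v$, a $Y$-word $F(v)$ containing the marker, and a number $\lag(v)\ge\tau+\rmax$.
\end{itemize}
A dictionary word $v$ which immediately follows a trigger and ends at time $s$ creates an \textbf{obligation}. The obligation is \textbf{met with margin $\gamma$} by an occurrence of $F(v)$ in the $Y$-trajectory which ends within $\tau-\gamma$ of the time $s-\lag(v)$. It is \textbf{met} if it is met with margin $0$. Rules from $Y$ to $X$ are defined symmetrically.

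Fix a finite family $\cR$ of rules, in both directions. There is an integer $M$ such that every obligation, together with the letters determining its trigger and a word meeting it, involves at most $M$ consecutive letters of each trajectory, all within time $M$ of the end of the dictionary word.

\subsection{States and moves}

A \textbf{state} $\omega=(p,s;q,t)$ consists of an $X$-past $p$ ending at time $s$ and a $Y$-past $q$ ending at time $t$. Its \textbf{offset} is $t-s$. Put
\[ \gamma_0:=8\max\{\ell_X,\ell_Y\},\qquad L:=\gamma_0+\max\{\rmax,\ell_X,\ell_Y\}+1. \]
All margins below are at most $\gamma_0$. A state is \textbf{free} if its offset is in $[-L,L]$ and, for every rule and every trigger of that rule in the state, the word following the trigger either has at most $J$ letters or is not a proper prefix of a dictionary word. The second condition depends only on the last $M$ letters of each past. It holds if both pasts end with long runs of $o$.

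A \textbf{move} from $\omega$ is a pair of words $(a,b)$, and it leads to the state with pasts $pa$ and $qb$. We say that it ends in a time interval if both of its words do. The move is \textbf{$\gamma$-legal} if
\begin{itemize}
\item it leads to a free state with offset in $[-L+\gamma,L-\gamma]$, and
\item every obligation whose dictionary word ends within the move is met, in the new state, with margin $\gamma$.
\end{itemize}
A concatenation of $\gamma$-legal moves is $\gamma$-legal.

Legality is stable under two kinds of perturbation. Say that two states are \textbf{$\eta$-close} if their offsets differ by at most $\eta$ and their corresponding pasts agree in the last $k(\eta)$ letters. By~\eqref{eq:distortion}, we may choose $k(\eta)$ so large that the following holds.

\begin{lemma}\label{lem:close}
Let $\omega$ be $\eta$-close to a free state $\omega'$. A $\gamma$-legal move from $\omega'$ is $(\gamma-3\eta)$-legal from $\omega$. In passing from $\omega'$ to $\omega$, the probabilities of its two words change by factors in $[e^{-\eta},e^\eta]$, and the time between the end of any of its $X$-letters and the end of any of its $Y$-letters changes by at most $3\eta$. \qed
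\end{lemma}

\begin{lemma}\label{lem:digit}
For all $N$ and $\eta>0$ there are distinct $X$-words $V_0,\dots,V_{N-1}$ of equal length with the following property. Replacing an occurrence of $V_i$ in the $X$-word $a$ of a move by $V_j$ changes $\mu_p[a]$ by a factor in $[e^{-\eta},e^\eta]$, changes the times of all later letters by at most $\eta$, and turns a $\gamma$-legal move into a $(\gamma-\eta)$-legal one.
\end{lemma}

\begin{proof}
Take $V_i:=o^{k+i}e\,o^{k+N-i}$ with $k$ large. Moving $e$ inside a long run of $o$ changes an ergodic sum of a H\"older function by an amount which tends to $0$ as $k\to\infty$. This gives the claims about probabilities and times, also for the last $M$ letters of $V_i$. The words $V_i$ contain no marker and share their first and last $k|o|$ letters, whereas dictionary words and the words meeting obligations do contain a marker. So for large $k$ no obligation, before or after the replacement, involves the part in which $V_i$ and $V_j$ may differ. The last $M$ letters of $pa$ are also unchanged.
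\end{proof}

\subsection{Plans}

Fix a state $(p,s;q,t)$. A probability measure $\alpha$ is a \textbf{$\kappa$-tilt} of $\mu_p$ if it has a density $\psi$ with respect to $\mu_p$ such that $\sup\psi\le e^\kappa\inf\psi$. Conditioning a $\kappa$-tilt of $\mu_p$ on $[a]$ and deleting $a$ gives a $\kappa$-tilt of $\mu_{pa}$. Below, $\alpha$ and $\beta$ denote tilts of $\mu_p$ and $\nu_q$.

A finitely supported measure $\pi$ on moves has two \textbf{densities},
\[ \pi^\alpha(x):=\sum_{(a,b):\,a\prec x}\frac{\pi(a,b)}{\alpha[a]},\qquad \pi^\beta(y):=\sum_{(a,b):\,b\prec y}\frac{\pi(a,b)}{\beta[b]}. \]
Each integrates to the total mass of $\pi$. We call $\pi$ a \textbf{plan} for $(\alpha,\beta)$ if both densities are identically $1$. This means that drawing $(a,b)$ from $\pi$, and continuing with the conditional laws of $\alpha$ and $\beta$, produces a coupling of $\alpha$ and $\beta$. We allow moves to carry labels recording how they were generated. Our first inductive property is:

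\begin{enumerate}[label=(P$_\gamma$),leftmargin=*]
\item There are $\kappa,D>0$ such that, from every free state and for all $\kappa$-tilts $\alpha$ and $\beta$, there is a plan supported on $\gamma$-legal moves whose two words are non-empty and have durations at most $D$.
\end{enumerate}

Assume (P$_\gamma$) for the rest of this section. We refer to these plans as \textbf{basic plans}. When no tilts are mentioned, a plan is for $(\mu_p,\nu_q)$.

Following a move by a plan for the conditional laws does not change the contribution of that move to either density. In particular, plans can be applied in succession. If this is done with untilted laws, then \emph{conditionally on the entire $X$-future} the moves are still drawn one after another: at a state with $X$-past $p$ and plan $\pi$, the move $(a,b)$ has conditional probability
\begin{equation}\label{eq:kernel}
\pi(a,b)/\mu_p[a]
\end{equation}
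if the unread part of the future begins with $a$, and $0$ otherwise.

\begin{lemma}\label{lem:run}
Let $\omega$ be free, let $\alpha,\beta$ be $\kappa$-tilts, and let $t_0$ be later than both times of $\omega$. Let $\pi$ be a measure on moves from $\omega$ which lead to free states and end by time $t_0$.
\begin{enumerate}[label=(\roman*)]
\item The moves of $\pi$ can be prolonged by $\gamma$-legal moves, without changing the densities, so that they all end in $[t_0,t_0+D+L]$.
\item The density $\pi^\alpha$ is constant on $[a]$ for every word $a$ which ends at time $t_0$ or later, and similarly for $\pi^\beta$.
\item If $(1-\pi^\alpha)\alpha$ and $(1-\pi^\beta)\beta$ are positive multiples of $\kappa$-tilts, then there is a measure $\rho$ on $\gamma$-legal moves ending in $[t_0,t_0+D+L]$ such that $\pi+\rho$ is a plan for $(\alpha,\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply basic plans as long as one of the two words ends before $t_0$. For (ii), note that a word ending by time $t_0$ is either a prefix of $a$ or incompatible with it. For (iii), the two residual measures have the same mass. Normalize them, apply (i) to the empty move to obtain a plan for them, and multiply this plan by that mass. By (ii), the resulting measure $\rho$ satisfies $\rho^\alpha=1-\pi^\alpha$ and $\rho^\beta=1-\pi^\beta$.
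\end{proof}

\begin{lemma}\label{lem:insert}
For every $D_1$ and all sufficiently small $c>0$ the following holds. Let one or two moves from a free state be given, having the same $X$-word $a$, having durations at most $D_1$ and leading to free states. Then there is a plan which gives weight $c\mu_p[a]$ to a labelled copy of each given move, and is otherwise supported on $\gamma$-legal moves. The durations of its words are bounded independently of the state, and none of its $X$-words ends before $a$ does.
\end{lemma}

\begin{proof}
The probabilities $\nu_q[b]$ of the given $Y$-words are bounded below in terms of $D_1$. So the labelled moves have densities of order $c$, and Lemma~\ref{lem:run}(iii) applies.
\end{proof}

We say that the given moves are \textbf{inserted}. By~\eqref{eq:kernel}, if the $X$-future begins with $a$, then each of them has conditional probability exactly $c$.

One use of insertion is to make $Y$ random given $X$. From a free state, let $a$ be a long padding of the $X$-past and $b$ a padding of the $Y$-past. Let $b'$ consist of a long padding, the excursion $e$ and another long padding. Choose $b$ and $b'$ to end within $\ell_Y$ of the end of $a$. No marker is completed, so $(a,b)$ and $(a,b')$ are $\gamma$-legal. Their durations can be bounded independently of the state, and neither of $b,b'$ is a prefix of the other. We call the plan in which these two moves are inserted the \textbf{coin plan}. An application of it is \textbf{active} if the $X$-word drawn begins with $a$. This has probability bounded below, independently of the state.

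\section{Steering}\label{sec:steering}

In this section $X$ follows a fixed word and $Y$ adjusts its timing. Everything also applies with the roles exchanged.

Let $\T:=\R/\ell_Y\Z$. A \textbf{passage} along an $X$-excursion $a$ is a pair $(b,\xi)$ of a $Y$-excursion and a real number. It describes the trajectories $o^{-\infty}a\,o^\infty$ and $o^{-\infty}b\,o^\infty$, with $a$ starting at time $0$ and $b$ at time $\xi$. The passage has margin $\gamma$ if all obligations created by these trajectories are met with margin $\gamma$. We say that it leads from $\xi$ to $\xi+g(b)-g(a)$, both taken in $\T$. Shifting $\xi$ by $u$ shifts both endpoints by $u$ and reduces the margin by at most $|u|$.

A \textbf{chain} is a finite sequence of $X$-excursions. A passage along a chain is a sequence of passages along its terms, each starting at the point of $\T$ where the previous one ends. A chain is \textbf{$(\eta,\gamma)$-steering} if there is $\phi\in\T$ such that, from every point of $\T$, some passage with margin $\gamma$ leads to within $\eta$ of $\phi$. We require that these passages use only finitely many $Y$-excursions and a bounded set of values of $\xi$. Our second inductive property is:

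\begin{enumerate}[label=(S$_\gamma$),leftmargin=*]
\item There is a $(\gamma/8,\gamma)$-steering chain, and likewise with $X$ and $Y$ exchanged.
\end{enumerate}

We shall show that the precision can be improved at will. The difficulty is that a fine adjustment may require $Y$ to follow words which create obligations. The next lemma provides the necessary freedom. Let $\Delta$ be the set of $d\in\T$ with the following property: for every $\xi\in\T$ there are an $X$-excursion and two passages along it from $\xi$, both with margin $\gamma$, whose endpoints differ by $d$.

\begin{lemma}\label{lem:fork}
If \textup{(P$_\gamma$)} holds, then $\Delta$ is infinite.
\end{lemma}

\begin{proof}
First, $g(e_j)\in\Delta$ for all $j$. Indeed, take the empty $X$-excursion, and let $Y$ follow either $e_j$ or the empty excursion. No marker occurs, so there are no obligations.

Next, let $w$ be a $Y$-word which may follow $o^{-\infty}$, and let $l$ be a letter which may follow $o^{-\infty}w$. We claim that
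\begin{equation}\label{eq:one-letter}
g(\overline{wl})-g(\overline w)\in\Delta .
\end{equation}
Take $\xi\in[0,\ell_Y)$ and apply basic plans repeatedly from the free state $(o^{-\infty},0;o^{-\infty},\xi)$. Since $[wl]$ has positive probability, there is a $\gamma$-legal move $(a',b')$ with $wl\prec b'$ in which $a'$ ends later than $wl$. Let $t$ be the time at which $w$ ends, and let $a''$ be the longest prefix of $a'$ ending by time $t$. We check that $(\overline w,\xi)$ and $(\overline{wl},\xi)$ are passages along $\overline{a''}$ with margin $\gamma$.

Padding completes no marker. So an obligation created on the $X$-side ends within $a''$. It is met in the move $(a',b')$ by a word ending before time $t$, which therefore lies in $o^{-\infty}w$. Similarly, an obligation created by either $Y$-trajectory ends within $wl$, hence by time $t+\rmax$. Since lags are at least $\tau+\rmax$, it is met by a word ending by time $t$, which therefore lies in $o^{-\infty}a''$. This proves~\eqref{eq:one-letter}.

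Suppose that $\Delta$ is finite. For each $k$, the differences $g(e_{j+k})-g(e_j)$ converge to $k\ell(z)$ as $j\to\infty$, so $k\ell(z)\in\Delta-\Delta$ in $\T$. Hence $\ell(z)/\ell_Y$ is rational. By the choice of $z$, all periods of $Y$ lie in $\ell_Y\Q$.

Now let $z'$ go around any closed orbit, and let $w_j$ consist of a fixed connecting word followed by $j$ copies of $z'$. The differences $g(\overline{w_{j+1}})-g(\overline{w_j})$ converge to the period of $z'$. By~\eqref{eq:one-letter}, each is a sum of $|z'|$ elements of $\Delta$, so they take finitely many values in $\T$, and the limit is one of these. Thus all periods lie in the group generated by $\ell_Y$ and representatives of $\Delta$. They therefore generate a finitely generated subgroup of $\ell_Y\Q$, which is cyclic. This contradicts non-arithmeticity.
\end{proof}

\begin{lemma}\label{lem:fine}
If \textup{(P$_\gamma$)} and \textup{(S$_\gamma$)} hold, then there is an $(\eta,\gamma/2)$-steering chain for every $\eta>0$.
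\end{lemma}

\begin{proof}
Let $\eta_0:=\gamma/8$, and let $\mathfrak a$ be an $(\eta_0,\gamma)$-steering chain with target $\phi$. The displacements of its passages take finitely many values in $\T$.

For $d\in\Delta$, take two passages from $\phi$ whose endpoints differ by $d$, and continue both along $\mathfrak a$. This gives a chain $\mathfrak c_d$ and two passages along it with margin $\gamma$, from $\phi$ to $\phi+u_d$ and to $\phi+u_d'$, where $|u_d|,|u_d'|\le\eta_0$. In $\T$, the difference $u_d'-u_d$ equals $d$ plus an element of a fixed finite set. By Lemma~\ref{lem:fork}, it takes infinitely many values in $[-2\eta_0,2\eta_0]$. So there are $d_1,d_2\in\Delta$ for which
\[ s:=(u'_{d_1}-u_{d_1})-(u'_{d_2}-u_{d_2}) \qquad\text{satisfies}\qquad 0<s<\min\{\eta,\eta_0\}. \]
Let $\mathfrak c$ be $\mathfrak c_{d_1}$ followed by $\mathfrak c_{d_2}$, and put $v:=u_{d_1}+u'_{d_2}$. By shifting the second halves, we obtain two passages along $\mathfrak c$ with margin $\gamma-\eta_0$. The lower one leads from $\phi$ to $\phi+v$, and the upper one from $\phi$ to $\phi+v+s$.

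Suppose that some chain leads every point of $\T$, with margin $\gamma/2$, into an arc $[\psi,\psi+\lambda]$ with $|\psi-\phi|\le\eta_0$ and $\lambda\le2\eta_0$. The chain $\mathfrak a$ is an example. Append $\mathfrak c$, using a shift of the upper passage for the points of $[\psi,\psi+s)$ and a shift of the lower passage for the other points. The shifts are at most $3\eta_0$, so the margin is at least $\gamma-4\eta_0=\gamma/2$. The image lies in an arc of length $\max\{\lambda-s,s\}$. Now append $\mathfrak a$, using on this whole arc shifts of a single passage from its left endpoint. We are back in the initial situation, with $\lambda$ replaced by $\max\{\lambda-s,s\}$. After finitely many repetitions the arc has length at most $s<\eta$.
\end{proof}

We next turn a steering chain into a single word. Let $J_0:=\lceil D/\rmin\rceil$, which bounds the number of letters in a word of a basic plan.

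\begin{lemma}\label{lem:word}
Assume \textup{(P$_\gamma$)} and \textup{(S$_\gamma$)}, and let $\eta\in(0,1)$. There are a free state $\omega_*=(o^{-\infty},0;o^{-\infty},\phi)$, an $X$-word $U$ with more than $J_0$ letters, and a number $D_1$ with the following property. Let $U=U'U''$ with $1\le|U'|\le J_0$, and let $\omega$ be a free state whose $X$-past ends with $U'$. Then there is a $(\gamma/3)$-legal move $(U'',b)$ from $\omega$, with durations at most $D_1$, which leads to a state $\eta$-close to $\omega_*$.
\end{lemma}

\begin{proof}
Take an $(\eta/2,\gamma/2)$-steering chain $(a_1,\dots,a_n)$, and represent its target by $\phi\in[0,\ell_Y)$. Put
\[ U:=o^{k_0}a_1o^{k_1}\cdots a_no^{k_n}. \]
Here the $k_i$ are large, and the numbers $k_i\ell_X$ are close to $\ell_Y\Z$. They can be arbitrarily large and arbitrarily close, by recurrence of circle rotations. Below, $o(1)$ refers to this limit, and by~\eqref{eq:distortion} it is uniform in $\omega$.

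Pad the $Y$-past of $\omega$. Measured from the start of $a_1$, the late copies of $o$ in this padding end within $o(1)$ of $\xi+\ell_Y\Z$, for some $\xi\in\T$. Let $(b_i,\xi_i)_{i\le n}$ be the steering passage from $\xi$. Let $b$ consist of the padding followed by $b_1,\dots,b_n$, with a run of $o$ after each. We can choose the lengths of the runs so that each $b_i$ starts at time $\xi_i+o(1)$ after the start of $a_i$. Indeed, $a_{i+1}$ starts at time $g(a_i)+k_i\ell_X+o(1)$ after the start of $a_i$, and $\xi_{i+1}=\xi_i+g(b_i)-g(a_i)$ in $\T$. In the same way, we can make the final offset lie within $\eta/2+o(1)$ of $\phi$. All the runs are long, since the $\xi_i$ and $b_i$ are bounded.

A dictionary word which ends within this move ends with $\star$, and hence ends inside some $a_i$ or $b_i$. Within distance $M$ of that place, the two trajectories agree with those of the $i$-th passage, up to time errors $o(1)$. So the obligation is met with margin $\gamma/2-o(1)$. The move ends with long runs of $o$, so it leads to a free state which is $\eta$-close to $\omega_*$.
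\end{proof}

\section{Adding a rule}\label{sec:step}

\begin{prop}\label{prop:step}
Suppose that $\cR$ satisfies \textup{(P$_\gamma$)} and \textup{(S$_\gamma$)}, and let $\epsilon\in(0,1)$. One can add to $\cR$ a rule from $X$ to $Y$, with tolerance at most $\epsilon$, so that:
\begin{enumerate}
\item the enlarged family satisfies \textup{(P$_{\gamma'}$)} and \textup{(S$_{\gamma'}$)} for some $\gamma'\in(0,\gamma]$;
\item with probability at least $1-\epsilon$, the $X$-trajectory creates an obligation under the new rule such that every word meeting it covers the time interval $[-1/\epsilon,1/\epsilon]$.
\end{enumerate}
\end{prop}

The idea is as follows. After a trigger, we first steer the pair of flows to the standard state $\omega_*$. We then run a fixed coupling from $\omega_*$, modified so that most of the $Y$-word becomes a function of the $X$-word. This leaves small errors in the marginals and a small probability of failure. We remove both by reserving one value of a ``digit'' in the $X$-word to mean that nothing is promised.

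\begin{proof}
Until Step~6, the words \emph{free}, \emph{legal} and \emph{basic} refer to $\cR$. Put
\[ \tau:=\min\{\epsilon,\gamma/2\},\qquad \gamma':=\tau/2,\qquad N:=\lceil10/\epsilon\rceil,\qquad \delta:=1/N,\qquad J:=J_0. \]
Let $\eta>0$ be much smaller than $\tau$ and than $\min\{\kappa,1\}/N$. The constants implicit in $O(\eta)$ and $O(N\eta)$ are absolute. The last parameter to be chosen is a large time $T$. \emph{Bounded} means bounded independently of $T$ and of the state.

By Lemma~\ref{lem:fine}, fix $(\gamma'/8,\gamma/2)$-steering chains in both directions. They and their passages involve finitely many $X$-excursions $a$. Let $n_0$ bound the number of markers in the paths $o^{-\infty}a\,o^\infty$. Take $V_0,\dots,V_{N-1}$ from Lemma~\ref{lem:digit}, and $U$ and $\omega_*$ from Lemma~\ref{lem:word}. Fix $c>0$ small enough for inserting the moves of Lemma~\ref{lem:word} and for the coin plans.

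\medskip\noindent\textbf{Step 1: the layout of a dictionary word.}
The set of triggers will be chosen at the end. Number the positions after a trigger by $1,2,\dots$. After the first $J$ positions, place finitely many \textbf{slots} of length $|V_0|$, followed by finitely many \textbf{windows} of length $|U|$. Put a long gap of fixed size before each slot and window. The base is mixing, so whatever precedes a gap, the next slot or window contains any prescribed word with probability bounded below.

The \textbf{digit} is the index $i$ of the word $V_i$ in the first slot containing one of these words, if there is such a slot. The \textbf{body} is the shortest word which starts at the beginning of the first window, ends with the marker, and has nominal duration in $[T,T+R]$, if there is such a word. If the $j$-th window contains $U$, and exactly $n$ earlier windows do, put $\sigma_j:=c(1-c)^n$. If it does not contain $U$, put $\sigma_j:=0$.

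Choose the number of slots, the number of windows and the bounded number $R$ so large that, whatever the past at the trigger, each of the following fails with probability at most $\eta$:
\begin{equation}\label{eq:layout}
\text{there is a digit};\qquad \text{there is a body};\qquad \textstyle\sum_j\sigma_j\ge1-\eta.
\end{equation}
For large $T$ a body $w$ covers all the windows, so we may write $\sigma_j(w)$. If $\sigma_j(w)>0$, write $w=uw^{(j)}$, where $u$ ends with the $j$-th window, and call $u$ a \textbf{stem}. The number of stems is bounded.

\medskip\noindent\textbf{Step 2: reaching the standard state.}
Let $\omega=(p,s;q,t)$ be a free state in which the trigger is followed by at most $J$ letters. Apply basic plans until the $X$-word first enters the first window. At that moment between $1$ and $J$ letters of the window have been read. If they form a prefix of $U$, apply the plan in which the move of Lemma~\ref{lem:word} is inserted. If the inserted move is drawn, declare success at this window and stop. Otherwise proceed in the same way to the next window. We take the gaps so long that a plan with an insertion never reaches the next window.

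This procedure is a plan from $\omega$, with $(\gamma/3)$-legal moves of bounded durations. On success it ends at a state which is $\eta$-close to $\omega_*$. By~\eqref{eq:kernel}, the conditional probability of success at the $j$-th window, given the $X$-future, is exactly $\sigma_j$. The point of the construction is that this does not depend on $\omega$.

\medskip\noindent\textbf{Step 3: the standard run.}
Let $\mu_*$ and $\nu_*$ be the laws of the futures at $\omega_*$. Define a plan $\Pi$ from $\omega_*$ in three stages.
\begin{enumerate}[label=(\alph*)]
\item Apply basic plans until the $X$-word ends at time $(1-\epsilon/5)T$ or later. Call the resulting move $H=(a_1,b_1)$ the \textbf{head}.
\item Apply coin plans until the $X$-word ends at time $T-R_1$ or later. Let $(a_2,b_2)$ be the entire move made so far.
\item Apply basic plans until the $X$-word ends at time $T+R_2$ or later.
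\end{enumerate}
Choose the bounded numbers $R_1$ and $R_2$ so that every word $w^{(j)}$ from Step~1, when it follows $o^{-\infty}$, ends later than every possible $a_2$ and earlier than $T+R_2$.

The number of applications in stage (b) is at least a fixed positive multiple of $T$, and each is active with conditional probability bounded below. So there is $c_1>0$, independent of $T$, such that at least $c_1T$ of them are active with probability tending to $1$. Fix $\chi>0$ with
\[ \vartheta:=e^{2\chi}(1-c)^{c_1}<1 . \]
Let $E$ be the event that there are at least $c_1T$ active applications, that $a_1$ and $b_1$ each contain more than $n_0$ markers, and that
\[ \mu_*[a_2]\le e^{-(h-\chi)T},\qquad \nu_*[b_2]\ge e^{-(h+\chi)T}. \]
This event is determined by stages (a) and (b). The two futures have laws $\mu_*$ and $\nu_*$, so~\eqref{eq:SMB} and the ergodic theorem give $\Pi(E)\to1$ as $T\to\infty$. This is the only place where equality of the entropies is used.

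Let $w'$ be one of the words $w^{(j)}$. By~\eqref{eq:kernel}, the conditional law of stages (a) and (b) is the same for all $X$-futures beginning with $w'$. Denote it by $Q(\cdot\mid w')$. Let $\Pi_{w',H}$ be the restriction of $\Pi$ to the event that the $X$-word begins with $w'$, the head is $H$, and $E$ holds. Its $X$-density on $[w']$ is $Q(H,E\mid w')$. We claim that its $Y$-density satisfies
\begin{equation}\label{eq:spread}
\Pi_{w',H}^{\nu_*}(y)\le\vartheta^T\,Q(H\mid w')\qquad\text{for all }y.
\end{equation}

Stage (c) does not change densities. So the left side is at most
\[ \sum \frac{\mu_*[a_2]\,Q(\mathfrak h\mid w')}{\nu_*[b_2]}\le e^{2\chi T}\,Q(H,\,E,\,b_2\prec y\mid w'), \]
where the sum is over the histories $\mathfrak h\in E$ of stages (a) and (b) with head $H$, $a_2\prec w'$ and $b_2\prec y$. Condition on $w'$ and on the history up to an active application of the coin plan. Each of the two inserted moves then has probability $c$, and at least one of them is incompatible with $y$. Thus each active application keeps the $Y$-word a prefix of $y$ with conditional probability at most $1-c$. Hence $Q(H,E,b_2\prec y\mid w')\le(1-c)^{c_1T}Q(H\mid w')$, which proves~\eqref{eq:spread}.

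\medskip\noindent\textbf{Step 4: making the head a function of the body.}
An \textbf{option} for a body $w$ is a pair $(j,H)$ such that $\sigma_j(w)>0$ and
\[ Q(H,E\mid w^{(j)})\ge\tfrac12Q(H\mid w^{(j)})>0 . \]
Give it the weight $W(w;j,H):=\sigma_j(w)\,Q(H,E\mid w^{(j)})$, and let $W(w)\le1$ be the total weight of all options. A head which violates the displayed condition has $Q(H,E\mid w^{(j)})\le Q(H,E^c\mid w^{(j)})$. Therefore
\[ W(w)\ge\sum_j\sigma_j(w)\big(1-2Q(E^c\mid w^{(j)})\big). \]
Call $w$ \textbf{good} if $W(w)\ge1-2\eta$. By~\eqref{eq:distortion}, the law of the future after a stem is at most a constant times $\mu_*$. Since $\Pi(E^c)\to0$, Markov's inequality and~\eqref{eq:layout} show that, for large $T$ and for every past at the trigger,
\begin{equation}\label{eq:good}
\text{there is a good body with probability at least }1-3\eta.
\end{equation}

Independently for every good body $w$, choose an option $\lambda(w)$ at random, with probabilities $W(w;j,H)/W(w)$. For a stem $u$ ending with the $j$-th window, define a measure $\Pi_u$ by reweighting $\Pi$ as follows. Call a move \textbf{main} if it belongs to some $\Pi_{w',H}$, where $w=uw'$ is a good body and $(j,H)$ is an option for $w$. Multiply the weight of such a move by
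\[ \frac{W(w)}{W(w;j,H)}\,\mathbf 1_{\{\lambda(w)=(j,H)\}} . \]
Leave all other weights unchanged. Each factor has expectation $1$.

For fixed $u$ and $y$, the density $\Pi_u^{\nu_*}(y)$ thus has expectation $1$. It is the sum of a non-negative constant and of independent non-negative terms, one for each good body $w=uw'$. By~\eqref{eq:spread} and the definition of an option, each of these terms is at most $2\vartheta^T/\sigma_j(w)\le C'\vartheta^T$, with $C'$ bounded. Bernstein's inequality gives
\[ \mathbb P\big(|\Pi_u^{\nu_*}(y)-1|>\eta\big)\le2\exp\Big(-\frac{\eta^2}{3C'\vartheta^T}\Big). \]
The density depends on at most a bounded multiple of $T$ letters of $y$, and the number of stems is bounded. By a union bound, for large $T$ we can fix the options $\lambda(w)$ so that
\begin{equation}\label{eq:rounded}
|\Pi_u^{\nu_*}(y)-1|\le\eta\qquad\text{for all }u\text{ and }y.
\end{equation}

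We can now define the dictionary of the new rule. It consists of the words $v$ which start at position $1$, have a non-zero digit, and end with a good body $w$. If $\lambda(w)=(j,(a_1,b_1))$, put
\[ F(v):=b_1,\qquad \lag(v):=r_{o^{-\infty}}(w^{(j)})-\phi-r_{o^{-\infty}}(b_1). \]
Neither depends on the digit. The lag differs from $\epsilon T/5$ by a bounded amount, so it exceeds $\tau+\rmax$. Since $E$ has positive probability together with this head, both $v$ and $F(v)$ contain more than $n_0$ markers.

\medskip\noindent\textbf{Step 5: an exact plan.}
Let $\omega$ be as in Step~2, and let $\alpha,\beta$ be $\eta$-tilts. We construct a plan for $(\alpha,\beta)$ which obeys the new rule.

Define a measure $\pi_1$ on moves from $\omega$ by first applying the plan of Step~2. After a success with stem $u$, continue with the moves and weights of $\Pi_u$. After failure at all windows, apply basic plans until the $X$-word is long enough to show whether there is a body. In both cases, every move shows whether there is a body, and contains the body if there is one. By Lemma~\ref{lem:close}, all moves of $\pi_1$ are $(\gamma/3)$-legal.

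By~\eqref{eq:rounded} and Lemma~\ref{lem:close}, $\pi_1^\beta=1+O(\eta)$. Consider the $X$-density at a future with a good body $w$, and let $\lambda(w)=(j,H)$. Up to factors $1+O(\eta)$, the main moves contribute
\[ \sigma_j(w)\,Q(H,E\mid w^{(j)})\cdot\frac{W(w)}{W(w;j,H)}=W(w), \]
and the other moves contribute $1-W(w)$. These contributions are $1+O(\eta)$ and $O(\eta)$. At a future without a good body no reweighting took place, and $\pi_1^\alpha=1+O(\eta)$.

Call a future or a move \textbf{eligible} if it has both a digit and a good body. Define $\pi_2$ from $(1-\delta)\pi_1$ by changing the digit in every eligible move. In a main move, replace it by a uniform element of $\{1,\dots,N-1\}$. In any other move, replace it by $0$. By Lemma~\ref{lem:digit}, and since $(1-\delta)N/(N-1)=1$,
\begin{equation}\label{eq:densities}
\pi_2^\beta=1-\delta+O(\eta),\qquad
\pi_2^\alpha=\begin{cases}
1+O(\eta)&\text{on eligible futures with non-zero digit},\\
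O(N\eta)&\text{on eligible futures with digit }0,\\
1-\delta+O(\eta)&\text{on all other futures}.
\end{cases}
\end{equation}
The first case is exactly the case in which the trigger is followed by a dictionary word. Every move of $\pi_2$ in this case is a main move. By Lemmas~\ref{lem:close} and~\ref{lem:digit}, it meets the new obligation with a time error of at most $4\eta\le\tau-\gamma'$.

Prolong $\pi_2$ by Lemma~\ref{lem:run}(i), so that $\pi_2^\alpha$ is constant on the cylinder of each of its $X$-words. Then divide the weight of each eligible move with non-zero digit by this constant. The resulting measure $\pi_3$ still satisfies~\eqref{eq:densities}, and now $\pi_3^\alpha$ is \emph{exactly} $1$ in the first case.

Consider the residual measures $\alpha':=(1-\pi_3^\alpha)\alpha$ and $\beta':=(1-\pi_3^\beta)\beta$, which have equal mass. The density of $\beta'$ with respect to $\nu_q$ is $\delta(1+O(N\eta))$. The density of $\alpha'$ with respect to $\mu_p$ is $0$, $1+O(N\eta)$ and $\delta(1+O(N\eta))$ in the three cases of~\eqref{eq:densities}. Let $\alpha''$ be obtained from $\alpha'$ by replacing the digit of every eligible future by a uniform element of $\{0,\dots,N-1\}$. By Lemma~\ref{lem:digit}, its density is $\delta(1+O(N\eta))$ everywhere. So $\alpha''$ and $\beta'$ are multiples of $\kappa$-tilts.

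By Lemma~\ref{lem:run}(i), there is a measure $\rho$ on $\gamma$-legal moves with $\rho^{\alpha''}=\rho^{\beta'}=1$, whose moves end at least one unit of time after all those of $\pi_3$. Let $\rho'$ be obtained from $\rho$ by setting the digit of every eligible move to $0$. For an eligible future $x$ with digit $0$, let $x_i$ be its version with digit $i$. Then
\[ \sum_{a\prec x}\frac{\rho'(a,b)}{\alpha'[a]}=\sum_{i=0}^{N-1}\sum_{a\prec x_i}\frac{\rho(a,b)}{N\alpha''[a]}=1 . \]
The left side also equals $1$ for a non-eligible $x$, since nothing was changed there. No move of $\rho'$ is eligible with non-zero digit. With Lemma~\ref{lem:run}(ii), this gives $(\rho')^\alpha=1-\pi_3^\alpha$ and $(\rho')^\beta=1-\pi_3^\beta$ everywhere.

Thus $\pi_3+\rho'$ is a plan for $(\alpha,\beta)$. Its moves are $(\gamma/3-\eta)$-legal, hence $\gamma'$-legal. Whenever the trigger is followed by a dictionary word, the new obligation is met with margin $\gamma'$. No move stops at a proper prefix of a dictionary word. Finally, all moves end within time $T+R_3$ of the trigger, for a bounded $R_3$.

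\medskip\noindent\textbf{Step 6: the triggers.}
Let $m$ be the measure on the base of $X$, let $S$ be the shift, and put $\bar r:=\int r\,dm$ and $n:=\lceil(1+\epsilon/20)T/\bar r\rceil$. By Rokhlin's lemma, there is a clopen set $B_0$ with $m(B_0)\ge(1-\epsilon/20)/n$ such that the sets $S^iB_0$, $0\le i<n$, are disjoint. (Approximate the base of a tower by a clopen set and remove the overlaps.) After a shift, all of these sets depend only on the past.

Let $G$ be the set of pasts whose last $n$ letters have nominal duration greater than $T+R_3$. Then $m(G)\to1$ as $T\to\infty$, and $m(S^iB_0\setminus G)\le m(G^c)/n$ for some $0\le i<n$. Take $B:=S^iB_0\cap G$. In every trajectory, distinct triggers are at least $n$ letters apart, and hence more than time $T+R_3$ apart. In particular, the closed orbit of $o$ has no triggers. For large $T$, the intensity of triggers is $m(B)/\bar r\ge(1-\epsilon/5)/T$. This completes the definition of the rule.

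We check (P$_{\gamma'}$) for the enlarged family, with $\eta$ in place of $\kappa$. Take a state which is free for the enlarged family. If a trigger of the new rule is followed by at most $J$ letters, use the plan of Step~5. Its moves end before another trigger can occur, so they are $\gamma'$-legal for the enlarged family. Otherwise, use a basic plan for $\cR$. In this case no trigger of the new rule is followed by a proper prefix of a dictionary word, and the move has at most $J$ letters on the $X$-side. So it completes no obligation of the new rule, and it leads to a state which is free for the enlarged family.

The steering chains fixed at the outset create no obligations under the new rule, since dictionary words contain more than $n_0$ markers. So (S$_{\gamma'}$) holds, and (1) is proved.

By Lemma~\ref{lem:digit}, the digit equals $0$ with probability at most $e^\eta/N$. Together with~\eqref{eq:layout} and~\eqref{eq:good}, this shows that a trigger is followed by a dictionary word with conditional probability at least $1-\epsilon/5$. If the trigger is at time $s$, then by~\eqref{eq:distortion} every word meeting the obligation covers $[s+R_4,\,s+(1-\epsilon/5)T-R_4]$, with $R_4$ bounded. These intervals are disjoint for distinct triggers. By stationarity, one of them contains $[-1/\epsilon,1/\epsilon]$ with probability at least $(1-\epsilon/5)^3-o(1)$ as $T\to\infty$. This proves (2).
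\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:hyperbolic}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Entropy is an isomorphism invariant, so it suffices to show that $X$ and $Y$ are finitarily isomorphic.

The empty family of rules satisfies (P$_{\gamma_0}$). Indeed, from a state $(p,s;q,t)$, draw the two futures independently, and stop each at the first letter which ends after time $\max\{s,t\}$. It satisfies (S$_{\gamma_0}$) trivially, as $\gamma_0/8\ge\max\{\ell_X,\ell_Y\}$. Apply Proposition~\ref{prop:step} repeatedly, with $\epsilon=2^{-n}$ at the $n$-th step, exchanging the roles of $X$ and $Y$ when $n$ is even.

Let $K_n$ be the set of pairs of trajectories in which all obligations of the first $n$ rules are met. It is invariant under the flow. It is also closed. Indeed, an obligation in a limit of pairs is present, at nearly the same time, in the approximating pairs, and the words meeting it there persist in the limit along a subsequence.

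The set $K_n$ supports a coupling of the two invariant measures. To see this, start at $(o^{-\infty},0;o^{-\infty},0)$ and apply basic plans forever. This gives a random element of $K_n$ whose futures have laws $\mu_{o^{-\infty}}$ and $\nu_{o^{-\infty}}$. Translate it by a uniform time in $[0,t]$, and take a subsequential weak limit as $t\to\infty$. By~\eqref{eq:distortion} and the ergodic theorem, the marginals of the limit are the invariant measures. Taking a further limit in $n$, we obtain a coupling $\mathsf P$ supported on the compact invariant set $K:=\bigcap_nK_n$.

By the Borel--Cantelli lemma, almost every $x$ satisfies the event in Proposition~\ref{prop:step}(2) for all large odd $n$. Suppose that $(x,y)$ and $(x,y')$ belong to $K$ for such an $x$. For all large odd $n$, the trajectories $y$ and $y'$ contain the same word, covering $[-2^n,2^n]$ in both, and ending at times which differ by at most $2^{1-n}$. Consider a letter of this word which is at bounded distance from time $0$. It is preceded in the word by a number of letters tending to infinity with $n$. By~\eqref{eq:distortion}, the durations of the rest of the word in $y$ and in $y'$ differ by an amount tending to $0$, and hence so do the times of this letter. Letting $n\to\infty$ gives $y=y'$.

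Thus the section of $K$ over almost every $x$ is a single point $\Phi(x)$. By symmetry, the same holds for almost every $y$. Let $K_0$ be the set of $(x,y)\in K$ for which both sections are single points. It is invariant and $\mathsf P(K_0)=1$. It is the graph of a bijection $\Phi$ between invariant sets of full measure, and $\Phi$ commutes with the flows and preserves the measures. Since $K$ is compact, $\Phi$ and $\Phi^{-1}$ are continuous on these sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
We use the following result of Bowen and Ruelle~\cite{Bowen73}, \cite[Lemma~2.1 and the proof of Theorem~3.3]{BR}. For every hyperbolic flow there are a Gibbs flow and a continuous measure-preserving factor map from it onto the hyperbolic flow, under which almost every point has a single preimage. By compactness, the inverse is continuous on the invariant set of points with a single preimage. So every hyperbolic flow is finitarily isomorphic to a Gibbs flow. If the former is weakly mixing, then so is the latter, which is therefore non-arithmetic. A composition of finitary isomorphisms is a finitary isomorphism, so the result follows from Theorem~\ref{thm:main}.
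\end{proof}

\end{document}
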